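\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}

\title{\bf Critical gradient sources and nonnegative Ricci curvature\\ allow only Euclidean bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider positive solutions of $-\Delta u=u^p|\nabla u|^q$, $0\le q<1$, on a complete manifold of dimension $n\ge3$ with nonnegative Ricci curvature. In $\R^n$, Bidaut-V\'eron, Garc\'{\i}a-Huidobro and V\'eron found a critical exponent $p_c$ at which there is a family of explicit solutions. We prove that there are no others: if $p=p_c$ and $u$ is not constant, then the manifold is $\R^n$ and $u$ belongs to this family. This holds for every $n$ and $q$, with no assumption on energy, decay or boundedness.

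The proof rests on a universal estimate of $\sup\times\inf$ type, obtained by a Bernstein argument for a hybrid transform of $u$. We also obtain the Liouville theorem for $1-q<p<p_c$ and, by a second Bernstein argument, for $1\le q<2$ and all $p>1-q$.
\end{abstract}

\section{Introduction}

\subsection{The problem}

We study positive $C^2$ solutions of
\begin{equation}\label{E}
-\Delta u=u^p|\nabla u|^q,\qquad 0\le q<2,\quad p+q>1,
\end{equation}
where $|\nabla u|^0=1$. Throughout the paper,
\begin{equation}\label{M}
(M,g)\ \text{ is smooth, complete and connected},\quad \partial M=\emptyset,\quad \dim M=n\ge3,\quad \Ric\ge0 .
\end{equation}
The model case is $M=\R^n$.

For $q=0$, \eqref{E} is the Lane--Emden equation. It has no positive solution on $M$ if $p<\frac{n+2}{n-2}$ \cite{GS}. For $p=\frac{n+2}{n-2}$, its positive solutions in $\R^n$ were classified in \cite{CGS} by moving planes. That method uses the Kelvin transform, which does not preserve the form of \eqref{E} when $q>0$.

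Bidaut-V\'eron, Garc\'{\i}a-Huidobro and V\'eron \cite{BGV} showed that \eqref{E} has nonconstant radial positive solutions in $\R^n$ exactly when $q<1$ and
\[
p\ge p_c:=1-q+\frac{(2-q)^2}{(1-q)(n-2)} .
\]
At $p=p_c$, known as the second critical exponent, they found the explicit solutions, or \emph{bubbles},
\begin{equation}\label{bubble}
U_{\mu,x_*}(x)=\Bigl(\frac{K\mu^{\theta-1}}{\mu^\theta+|x-x_*|^\theta}\Bigr)^{(n-2)/\theta},
\qquad \mu>0,\quad x_*\in\R^n,
\end{equation}
where $\theta=\frac{2-q}{1-q}$ and $K^{2-q}=(n-2+\theta)(n-2)^{1-q}$.

It was conjectured that all positive entire solutions are constant when $q\ge1$ or $p<p_c$; see \cite{Lu} for the formulation. The sharp range was reached for $q\le\frac1{n-1}$ by Ma and Wu \cite{MW}, and for $q\le1-\frac1{\sqrt{n-1}}$ or $q\ge\frac53$ by Lu \cite{Lu}. Other ranges are covered in \cite{BGV,FPS,BV,HHW,LZh}. The subcritical case, for the $m$-Laplacian, is the subject of the recent preprint \cite{WYZ} of Wu, Yan and Zhu.

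Our main concern is the critical case, and the following question:
\begin{equation}\label{OP}
\begin{gathered}
\text{If $p=p_c$ and \eqref{E} has a nonconstant positive solution $u$ on $M$,}\\
\text{must $M$ be Euclidean and $u$ be a bubble?}
\end{gathered}
\end{equation}
For $q>0$, the closest result is due to Dou, Shi, Wu and Zhu \cite{DSWZ}, who obtained rigidity in dimensions $n=3,4,5$ by integral identities. We know of no unconditional answer for $q>0$ and $n\ge6$, even in $\R^n$. For $q=0$ on manifolds, the results known to us require either $n\le5$ or an extra hypothesis, such as decay or finite energy \cite{FMM,CM,CFP}. We show that the answer to \eqref{OP} is always positive.

\subsection{Main results}

We write $B(x,R)$ for the open geodesic ball and $|B|$ for its volume.

\begin{theorem}[Classification]\label{thm:class}
Assume \eqref{M} and
\begin{equation}\label{range}
0\le q<1,\qquad 1-q<p\le p_c .
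\end{equation}
If \eqref{E} has a nonconstant positive solution $u$ on $M$, then $p=p_c$, $M$ is isometric to $\R^n$, and $u$ is one of the functions \eqref{bubble}.
\end{theorem}

The main ingredient is a local estimate that remains valid at the critical exponent. Set
\begin{equation}\label{nu}
\nu:=\frac{(2-q)^2}{(1-q)(p+q-1)} .
\end{equation}
Under \eqref{range} we have $\nu\ge n-2$, with equality exactly when $p=p_c$.

\begin{theorem}[Universal estimate]\label{thm:univ}
Assume \eqref{M} and \eqref{range}. Let $u$ be a positive solution of \eqref{E} in $B(x,R)$ with $\nabla u(x)\ne0$, and let $m=\inf_{B(x,R)}u$. Then
\begin{equation}\label{univ}
u(x)\,m^{1-q}\le CR^{-(1-q)\nu},
\qquad
m^{1/\nu}\,\bigl|\nabla u^{-1/\nu}(x)\bigr|\le CR^{-1},
\end{equation}
where $C$ depends only on $n,p,q$.
\end{theorem}

For $q\ge1$ there is no critical exponent, and the estimate is simpler.

\begin{theorem}\label{thm:large}
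Assume \eqref{M}, $1\le q<2$ and $p+q>1$. Every positive solution of \eqref{E} in $B(x,R)$ satisfies
\[
|\nabla u(x)|\le C(n,p,q)R^{-1}u(x).
\]
In particular, every positive solution on $M$ is constant.
\end{theorem}

\subsection{Remarks and discussion}

\begin{remark}\emph{(The subcritical range)}
Theorems~\ref{thm:class} and \ref{thm:large} contain the Liouville conjecture above for all exponents in \eqref{E}. We have not compared the hypotheses of \cite{WYZ} with ours in detail, and we claim no priority for the subcritical statements. The principal contribution of this paper is the case $p=p_c$ of Theorems~\ref{thm:class} and \ref{thm:univ}.
\end{remark}

\begin{remark}\emph{(Meaning and sharpness of \eqref{univ})}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For $q=0$, the points where $\nabla u\ne0$ are dense. At $p=p_c$ we therefore get
\[
\sup_{B(x,R)}u\cdot\inf_{B(x,2R)}u\le C(n)R^{2-n}.
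\]
In $\R^n$ this is Schoen's Harnack inequality; see \cite{LZ}. Here it holds under \eqref{M} alone, with no control of the sectional curvature, the injectivity radius or the volume of balls.
\item For $q>0$, constants solve \eqref{E}, so the condition $\nabla u(x)\ne0$ cannot be dropped.
\item For a bubble, the two sides of each inequality in \eqref{univ} have the same order as $R\to\infty$. For $p>p_c$, Theorem~\ref{thm:class} fails because of the radial solutions of \cite{BGV}.
\end{enumerate}
\end{remark}

\begin{remark}\emph{(Related methods)}
A related argument appears in the work of Souplet and Torebek \cite{ST} on $u_t-\Delta u=u^p-\mu|\nabla u|^q$. They apply the Bernstein method to a transform of $u$ that behaves differently at the two ends of the range of $u$. They then use the resulting Lipschitz bound to carry information from an outer region to the region where $u$ is large. Our argument resembles this scheme, with the inverse of the bubble profile as the transform.

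Comparing the gradient with that of a model solution is an older idea; see \cite{Mod,Kro,Col}. For $q=0$, the function $P$ below is the one used in \cite{CFP}. Related auxiliary functions for $q>0$ appear in \cite{MW,DSWZ,Lu}. The point selection in Section~\ref{sec:univ} is standard \cite{LZ,PQS}, and Lemma~\ref{lem:growth} adapts the nondegeneracy argument for the obstacle problem \cite{Caf}. For the critical $m$-Laplace equation in $\R^n$ without gradient term, the link between Harnack inequalities and classification is developed by Zhang \cite{Zh} through blow-up analysis. Our proof of \eqref{univ} uses no blow-up limit, which is why it applies to all manifolds satisfying \eqref{M}.
\end{remark}

\subsection{Strategy}

We associate with $u$ a function $P$ that is constant for bubbles and satisfies a maximum principle. After scaling, the inequality $P\le1$ says that a hybrid transform $Z$ of $u$ is $1$-Lipschitz. For the corresponding bubble, $Z$ is the distance to the center.

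At $p=p_c$, the Bernstein inequality for $P$ has no coercive term, so the usual cut-off argument fails. We replace it by three facts. Suppose that $\max Z=r/16$ on a ball of radius $r\ge1$.
\begin{enumerate}[label=(\roman*)]
\item For small $\delta$, the component of $\{Z<\delta r\}$ through the center stays inside the ball of radius $r/2$. This follows from the Lipschitz bound and the weak Harnack inequality.
\item On that component, $P$ is largest on the boundary, where $Z=\delta r$.
\item Where $Z\ge\delta r$, a barrier shows that $P\le1-\eps_0$.
\end{enumerate}
Thus $P$ cannot be nearly maximal at the center of a large ball on which $Z$ grows slowly. This gives Theorem~\ref{thm:univ}. For an entire solution, that theorem implies that $P$ is bounded and attains its maximum. The strong maximum principle then identifies $Z$ with a distance function.

\subsection{Organization}

Section~\ref{sec:P} introduces $P$ and $Z$. Theorems~\ref{thm:univ}, \ref{thm:class} and \ref{thm:large} are proved in Sections~\ref{sec:univ}, \ref{sec:class} and \ref{sec:large}, in that order. Appendix~\ref{sec:app} states the classical results that we use. Unless stated otherwise, constants depend only on $n,p,q$.

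\section{The Bernstein function and the hybrid transform}\label{sec:P}

\subsection{A normalized equation}

Let $u$ be a positive solution of \eqref{E} in an open set. Put
\[
\gamma:=2-q,\qquad k:=\frac{\gamma}{p+q-1},\qquad a:=k+1,
\]
and
\[
V:=(ak^{1-q})^{1/\gamma}\,u^{-1/k},\qquad \tau:=|\nabla V|,\qquad P:=\frac{\tau^\gamma+1}{V}.
\]
The function $v=u^{-1/k}$ satisfies $v\Delta v=a|\nabla v|^2+k^{q-1}|\nabla v|^q$. Hence
\begin{equation}\label{V}
\Delta V=a\,\frac{\tau^2+\tau^q}{V}=a\tau^qP .
\end{equation}
Equation \eqref{V} and hypothesis \eqref{M} are invariant under the scaling
\begin{equation}\label{scaling}
(g,V)\mapsto(\lambda^2g,\lambda V),\qquad\lambda>0,
\end{equation}
which multiplies distances by $\lambda$ and divides $P$ by $\lambda$.

Let $\cR:=\{\tau>0\}$. The function $P$ is continuous everywhere, and $V$ and $P$ are smooth in $\cR$ by elliptic regularity. If $B$ is a connected open set that meets $\cR$, then
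\begin{equation}\label{flat}
\sup_BP=\sup_{B\cap\cR}P .
\end{equation}
Indeed, $P$ is constant on each component of $B\setminus\overline\cR$, and each such component has a boundary point in $B\cap\overline\cR$.

In $\cR$, a subscript $1$ denotes differentiation in the direction $e_1=\nabla V/\tau$. Complete $e_1$ to an orthonormal basis. Then $V_{11}=\tau_1$ and
\[
|\nabla^2V|^2-|\nabla\tau|^2\ge\sum_{i\ge2}V_{ii}^2 .
\]
Bochner's formula and $\Ric\ge0$ therefore give
\begin{equation}\label{Bochner}
\tau\Delta\tau\ge\frac{(\Delta V-\tau_1)^2}{n-1}+\tau(\Delta V)_1\quad\text{in }\cR .
\end{equation}

From now until the end of Section~\ref{sec:class} we assume \eqref{range}. We set $\sigma:=1-q=\gamma-1>0$ and keep the notation $\theta=\gamma/\sigma$. Then
\begin{equation}\label{ids}
\frac1\gamma+\frac1\theta=1,\qquad k\theta=\nu\ge n-2,\qquad a\gamma=(\nu+1)\sigma+1,\qquad(\theta-1)q=\theta-2 .
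\end{equation}

\subsection{The Bernstein inequality}

\begin{lemma}\label{lem:bern}
In $\cR$, define
\[
\cL:=\Delta-X\cdot\nabla,\qquad X:=\Bigl(\frac{aqP}{\tau^\gamma}+\frac{a\gamma-2}{V}\Bigr)\nabla V .
\]
Then, in $\cR$,
\begin{equation}\label{LP}
\cL P\ge0,\qquad \cL(V^k)>0,\qquad \cL(\log V)=V^{-2}\tau^q\,(a\sigma-k\tau^\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi:=VP_1/\tau$. Differentiating $\tau^\gamma=PV-1$ and using \eqref{V} and \eqref{ids}, we find
\[
\tau_1=\frac{\tau^q}{\gamma}(P+\xi),\qquad
\Delta V-\tau_1=\frac{\tau^q}{\gamma}\bigl((\nu+1)\sigma P-\xi\bigr).
\]
The terms in $P\xi$ cancel in the following sum:
\[
\frac{(\Delta V-\tau_1)^2}{\nu+1}+\sigma\tau_1^2
=\frac a\gamma\,\tau^{2q}\Bigl(\sigma P^2+\frac{\xi^2}{\nu+1}\Bigr)\ge\frac{a\sigma}\gamma\,\tau^{2q}P^2 .
\]
Also, by \eqref{V},
\[
\tau(\Delta V)_1=\frac{aq}\gamma\,\tau^{2q}P(P+\xi)+a\tau^{q+1}P_1 .
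\]
Since $n-1\le\nu+1$ and $\sigma+q=1$, inequality \eqref{Bochner} yields
\[
\Delta(\tau^\gamma)=\gamma\tau^{-q}\bigl(\tau\Delta\tau+\sigma|\nabla\tau|^2\bigr)
\ge a\tau^qP^2+aq\tau^{q-1}PVP_1+a\gamma\tau P_1 .
\]
On the other hand,
\[
\Delta(\tau^\gamma)=\Delta(PV)=V\Delta P+2\tau P_1+a\tau^qP^2 .
\]
Comparing the two expressions gives $\cL P\ge0$.

Next, \eqref{V} gives $\cL V=V^{-1}\tau^q\bigl(a\sigma+(1-k)\tau^\gamma\bigr)$. By the chain rule, $\cL(V^k)=ka\sigma V^{k-2}\tau^q>0$, and the formula for $\cL(\log V)$ follows in the same way.
\end{proof}

\subsection{Passing through critical points}

When $q>0$, the drift $X$ is singular at critical points of $V$. We deal with these points by a growth estimate whose constant is sharp. Set
\[
c(\lambda):=\theta^{-\theta}\lambda^{\theta-1},\qquad\lambda>0 .
\]

\begin{lemma}[Growth]\label{lem:growth}
Let $V$ solve \eqref{V} near $\overline B(x,r)$. If $x\in\cR$ and $P\ge\lambda>0$ in $B(x,r)$, then
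\[
\max_{\overline B(x,r)}V\ge V(x)+c(\lambda)\,r^\theta .
\]
\end{lemma}

\begin{proof}
Let $0<c<c(\lambda)$ and $d=d(x,\cdot)$. Let $y$ be a maximum point of $V-cd^\theta$ in $\overline B(x,r)$. Since $\nabla V(x)\ne0$ and $\theta>1$, we have $y\ne x$.

Suppose that $d(y)<r$. By Proposition~\ref{prop:comp}(i), at $y$ we have
\[
\tau=c\theta d^{\theta-1},\qquad \Delta V\le c\theta(\theta+n-2)d^{\theta-2}\le ac\theta^2d^{\theta-2}.
\]
But \eqref{V} and \eqref{ids} give $\Delta V\ge a\lambda(c\theta)^qd^{\theta-2}$ at $y$. Hence $\lambda\le\theta(c\theta)^\sigma$, that is, $c\ge c(\lambda)$. This is a contradiction.

So $d(y)=r$ and $V(y)\ge V(x)+cr^\theta$. Let $c\uparrow c(\lambda)$.
\end{proof}

\begin{lemma}[Maximum principle]\label{lem:MP}
Let $D$ be a bounded open set with $\partial D\ne\emptyset$, and let $V$ solve \eqref{V} near $\overline D$. Then $\max_{\overline D}P=\max_{\partial D}P$.
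\end{lemma}

\begin{proof}
Take $\eps>0$ so small that $\phi(t):=t^{-1}+\eps t^k$ has negative derivative on $[\min_{\overline D}V,\max_{\overline D}V]$. Set
\[
F:=P+\eps V^k=\frac{\tau^\gamma}{V}+\phi(V).
\]
It suffices to show that $F$ attains its maximum over $\overline D$ on $\partial D$, and then to let $\eps\to0$.

Suppose not. The set of maximum points is then a compact subset of $D$. Since $M$ is connected, this set has a boundary point $x$. By \eqref{LP}, $x\notin\cR$. On the other hand $x\in\overline\cR$, for otherwise $F$ would be constant near $x$.

Let $V_0=V(x)$. The inequality $F\le F(x)$ reads
\[
\tau^\gamma\le V\bigl(\phi(V_0)-\phi(V)\bigr)\quad\text{in }D,
\]
and in particular $V\ge V_0$ in $D$. Since $0<-V_0\phi'(V_0)<1/V_0=P(x)$, we can choose
\[
-V_0\phi'(V_0)<\lambda_1<\lambda_2<P(x).
\]
For small $r$ we then have $\tau^\gamma\le\lambda_1(V-V_0)$ and $P\ge\lambda_2$ in $B(x,2r)\subset D$. The first inequality makes $(V-V_0)^{1/\theta}$ Lipschitz along curves, with constant $\lambda_1^{1/\gamma}/\theta$. Therefore
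\[
V\le V_0+c(\lambda_1)\,d(x,\cdot)^\theta\quad\text{in }B(x,2r).
\]
Now apply Lemma~\ref{lem:growth} in $B(x_j,r)$, where $x_j\in\cR$ and $x_j\to x$. We get
\[
c(\lambda_2)r^\theta\le c(\lambda_1)\bigl(r+d(x,x_j)\bigr)^\theta ,
\]
which is false for large $j$.
\end{proof}

\subsection{The hybrid transform}

In an open set where $P\le1$, we have $V\ge1$ and $\tau^\gamma\le V-1$. There we define
\begin{equation}\label{Z}
Z:=\theta\,(V-1)^{1/\theta}.
\end{equation}
Thus $Z$ behaves like a multiple of $u^{-1/\nu}$ for small $u$. It vanishes like a $\theta$-th root when $u$ reaches the largest value allowed by $P\le1$.

\begin{lemma}\label{lem:Z}
In an open set where $P\le1$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $Z$ is $1$-Lipschitz along curves. In $\{Z>0\}$,
\begin{equation}\label{gradZ}
|\nabla Z|^\gamma=\frac{\tau^\gamma}{V-1}=1-(1-P)\frac V{V-1},
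\qquad \Delta Z\ge-\frac{\theta}{\gamma Z}.
\end{equation}
\item For $0\le b\le1$, in the set $\{V>b\}$,
\begin{equation}\label{superh}
-\Delta\bigl((V-b)^{-k}\bigr)=ak\,(V-b)^{-k-2}\,\tau^q\,(1-bP)\ge0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $b<1$, the gradient of $\theta(V-b)^{1/\theta}$ has length $\tau(V-b)^{-1/\gamma}\le1$. Letting $b\uparrow1$ gives the Lipschitz bound. In $\{Z>0\}$ we have $\nabla Z=(V-1)^{-1/\gamma}\nabla V$, which gives the first formula in \eqref{gradZ}. Moreover
\[
\Delta Z=(V-1)^{-1/\gamma}\Delta V-\frac{\theta|\nabla Z|^2}{\gamma Z},
\]
and $\Delta V\ge0$. This gives the second formula.

Finally, the left-hand side of \eqref{superh} equals $k(V-b)^{-k-2}\bigl((V-b)\Delta V-a\tau^2\bigr)$. It remains to insert \eqref{V} and $\tau^\gamma=PV-1$.
\end{proof}

\section{The universal estimate}\label{sec:univ}

\subsection{Confinement of sublevel sets}

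\begin{lemma}\label{lem:conf}
For each $\eta\in(0,1)$ there is $\delta\in(0,\eta/2)$, depending only on $\eta,n,p,q$, with the following property. Suppose that $V$ solves \eqref{V} with $P\le1$ in $B(x,2r)$, and that
\[
Z(x)<\delta r,\qquad \max_{\overline B(x,r)}Z\ge\eta r .
\]
Then the connected component of $\{Z<\delta r\}$ containing $x$ lies in $B(x,r/2)$.
\end{lemma}

\begin{proof}
Suppose that the component leaves $B(x,r/2)$. It then contains points $z_i$ with $d(x,z_i)=2i\delta r$, for all integers $0\le i\le\frac1{4\delta}$. There are at least $\frac1{4\delta}$ balls $B(z_i,\delta r)$. They are disjoint and contained in $B(x,r)$, and $Z\le2\delta r$ on each of them by Lemma~\ref{lem:Z}(i). By Proposition~\ref{prop:comp}(ii),
\[
|B(z_i,\delta r)|\ge(\delta/2)^n|B(z_i,2r)|\ge(\delta/2)^n|B(x,r)| .
\]

Let $s:=\frac{n-1/2}{n-2}<\frac n{n-2}$. Apply Proposition~\ref{prop:harn}(ii) to the superharmonic functions $(V-b)^{-k}$, and let $b\uparrow1$. Since $(V-1)^{-k}=(Z/\theta)^{-\nu}$, we obtain
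\[
\frac1{4\delta}\Bigl(\frac\delta2\Bigr)^n(2\delta r)^{-\nu s}
\le\frac1{|B(x,r)|}\int_{B(x,r)}Z^{-\nu s}\le C(\eta r)^{-\nu s}.
\]
As $\nu s\ge n-\frac12$, this implies $\delta^{-1/2}\le C\eta^{-\nu s}$, which fails for small $\delta$.
\end{proof}

\subsection{A gap in the outer region}

\begin{lemma}\label{lem:outer}
For each $\delta\in(0,1)$ there is $\eps_0\in(0,1)$, depending only on $\delta,n,p,q$, with the following property. Let $r\ge1$, and let $V$ solve \eqref{V} with $P\le1$ near $\overline B(x_1,r/2)$. If
\[
Z\le r/16\ \text{ in }\overline B(x_1,r/2),\qquad Z(x_1)\ge\delta r,
\]
then $P(x_1)\le1-\eps_0$.
\end{lemma}

\begin{proof}
Let $d=d(x_1,\cdot)$ and $A:=1+(2\theta/\delta)^\theta$. With $\beta\ge3$ to be chosen, set
\[
w:=Z-\frac{\delta r}2-\frac{d^2}{4r},\qquad F:=P+\frac1{4A}\Bigl(\frac{w_+}r\Bigr)^\beta .
\]
We claim that $F\le1$ in $\overline B(x_1,r/2)$. Since $w(x_1)\ge\delta r/2$, the lemma will follow with $\eps_0=(\delta/2)^\beta/(4A)$.

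Suppose that $F$ has a maximum larger than $1$ at a point $y$. Then $w(y)>0$. Since $w<0$ where $d=r/2$, the point $y$ is interior. All the following computations are made at $y$. By Proposition~\ref{prop:comp}(i), we may treat $d^2$ as a smooth function with $|\nabla d^2|\le r$ and $\Delta d^2\le2n$.

We have $w\le Z\le r$, hence $P>1-\frac1{4A}$. Also $Z\ge\delta r/2\ge\delta/2$, hence $V/(V-1)\le A$. By \eqref{gradZ},
\[
\tfrac34(V-1)\le\tau^\gamma\le V-1,\qquad \tfrac34\le|\nabla Z|\le1 .
\]
It follows that $y\in\cR$, that $\frac12\le|\nabla w|\le\frac54$, and that
\[
|X|\le\frac{C\tau}{V-1}\le C(V-1)^{-1/\theta}=\frac{C\theta}Z .
\]
Together with \eqref{gradZ}, this gives
\[
\cL w\ge-\frac CZ-\frac n{2r}\ge-\frac{C_1}w,\qquad C_1=C_1(n,p,q).
\]
Choose $\beta:=4C_1+3$. Then
\[
\cL(w^\beta)=\beta w^{\beta-2}\bigl(w\,\cL w+(\beta-1)|\nabla w|^2\bigr)>0 .
\]
By \eqref{LP} we get $\cL F>0$, which is impossible at an interior maximum.
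\end{proof}

\subsection{Transfer to the core}

\begin{proposition}\label{prop:gap}
There is $\eps_0=\eps_0(n,p,q)\in(0,1)$ with the following property. Let $\rho\ge1$, and let $V$ solve \eqref{V} with $P\le1$ in $B(x_0,2\rho)$. If $x_0\in\cR$ and $Z\le\rho/16$ in $\overline B(x_0,\rho)$, then $P(x_0)\le1-\eps_0$.
\end{proposition}

\begin{proof}
The function $\zeta(r):=\max_{\overline B(x_0,r)}Z$ is continuous. We first check that $\zeta(1)\ge\frac12$. If $V>2$ somewhere in $\overline B(x_0,1)$, then $\zeta(1)\ge\theta$. Otherwise $P\ge\frac12$ in this ball, and Lemma~\ref{lem:growth} gives
\[
\zeta(1)\ge\theta\,c(\tfrac12)^{1/\theta}=2^{-1/\gamma}\ge\tfrac12 .
\]
Since $\zeta(\rho)\le\rho/16$, there is $r\in[1,\rho]$ with $\zeta(r)=r/16$.

Let $\delta$ be given by Lemma~\ref{lem:conf} for $\eta=\frac1{16}$. We claim that there is $x_1\in\overline B(x_0,r/2)$ with
\[
Z(x_1)\ge\delta r,\qquad P(x_1)\ge P(x_0).
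\]
If $Z(x_0)\ge\delta r$, take $x_1=x_0$. Otherwise let $D$ be the component of $\{Z<\delta r\}$ containing $x_0$. By Lemma~\ref{lem:conf}, $D\subset B(x_0,r/2)$. Its boundary is nonempty because $\zeta(r)>\delta r$, and $Z=\delta r$ on $\partial D$. Lemma~\ref{lem:MP} now provides $x_1\in\partial D$.

Since $\overline B(x_1,r/2)\subset\overline B(x_0,r)$, Lemma~\ref{lem:outer} applies and gives $P(x_1)\le1-\eps_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:univ}}

We show that
\begin{equation}\label{Pest}
P(x)\le CR^{-\gamma}S^{\sigma},\qquad S:=\sup_{B(x,R)}V .
\end{equation}
This implies \eqref{univ}, because $V^{-1}\le P$ and $|\nabla V^{1/\theta}|^\gamma\le P$, while $V$ is a constant multiple of $u^{-1/k}$ and $k\gamma=\sigma\nu$. By proving \eqref{Pest} for smaller radii and passing to the limit, we may assume that $u$ is a positive solution near $\overline B(x,R)$.

\medskip
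\noindent\emph{Step 1: choice of a point.}
Fix $\eps\in(0,1)$ with $(1-\eps)^{2\gamma}>1-\eps_0$, where $\eps_0$ is given by Proposition~\ref{prop:gap}. Let
\[
h:=\sup_{y\in\cR\cap B(x,R)}P(y)^{1/\gamma}\bigl(R-d(x,y)\bigr)\in(0,\infty).
\]
Choose $x_0\in\cR\cap B(x,R)$ such that $P(x_0)^{1/\gamma}R_0\ge(1-\eps)h$, where $R_0:=R-d(x,x_0)$. Define $\lambda$ by
\[
\lambda^{1/\gamma}=\frac h{(1-\eps)R_0}.
\]
Then $P\le\lambda$ in $\cR\cap B(x_0,\eps R_0)$, and hence in all of $B(x_0,\eps R_0)$ by \eqref{flat}. Moreover
\[
P(x_0)\ge(1-\eps)^{2\gamma}\lambda>(1-\eps_0)\lambda .
\]

\noindent\emph{Step 2: scaling.}
Apply \eqref{scaling} with this $\lambda$, and put $2\rho:=\eps\lambda R_0$. The rescaled solution satisfies $P(x_0)>1-\eps_0$, and in $B(x_0,2\rho)$ it satisfies
\[
P\le1,\qquad 1\le V\le\lambda S,\qquad Z\le\theta(\lambda S)^{1/\theta}.
\]
If $\theta(\lambda S)^{1/\theta}\le\rho/16$, then $\rho\ge1$, and Proposition~\ref{prop:gap} is contradicted. Therefore $\eps\lambda R_0<32\,\theta(\lambda S)^{1/\theta}$, that is,
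\[
h\le\lambda^{1/\gamma}R_0<32\,\theta\,\eps^{-1}S^{1/\theta}.
\]
Since $x\in\cR$, we have $P(x)^{1/\gamma}R\le h$. This proves \eqref{Pest}. \qed

\section{Classification of entire solutions}\label{sec:class}

Let $u$ be a nonconstant positive solution on $M$. Since $u$ is superharmonic, $M$ is not compact. Fix $o\in\cR$, and write $B_R=B(o,R)$ and $d_o=d(o,\cdot)$.

\subsection{Exclusion of subcritical exponents}

By Proposition~\ref{prop:comp}(i) and the maximum principle,
\[
u\ge(d_o^{2-n}-R^{2-n})\min_{\partial B_1}u\quad\text{in }B_R\setminus B_1 .
\]
Letting $R\to\infty$, we get $V\le C_u(1+d_o)^{\theta(n-2)/\nu}$ on $M$, for some constant $C_u$ depending on $u$. For $x\in\cR$, estimate \eqref{Pest} then gives
\[
P(x)\le C\,C_u^{\sigma}\,R^{-\gamma}\bigl(1+d_o(x)+R\bigr)^{\gamma(n-2)/\nu},\qquad R>0 .
\]
Let $R\to\infty$. If $\nu>n-2$, we obtain $P(x)=0$, which is impossible. Hence $\nu=n-2$, that is, $p=p_c$. The same limit shows that $P$ is bounded in $\cR$.

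By \eqref{flat} and \eqref{scaling}, we may assume from now on that
\[
\sup_MP=\sup_\cR P=1 .
\]
Then $Z$ is defined and $1$-Lipschitz on $M$. Estimate \eqref{Pest} at the point $o$ shows that
\begin{equation}\label{lower}
\sup_{B_R}V\ge c_0R^\theta\quad\text{for all }R>0,
\end{equation}
with $c_0>0$ depending on $P(o)$.

\subsection{Attainment of the maximum}

\begin{lemma}\label{lem:proper}
For each $t>1$, the set $\cR\cap\{V\le t\}$ is bounded.
\end{lemma}

\begin{proof}
Here constants may depend on $t$ and $c_0$. Let $f:=V^{-k}$, so that $-\Delta f=akV^{-k-2}\tau^q$ by \eqref{superh}.

\smallskip
\noindent\emph{Upper bound for the total mass.}
The function $\varphi:=(1-d_o^2/(4R^2))_+^2$ is at least $\frac9{16}$ in $B_R$. By Proposition~\ref{prop:comp}(i), it satisfies $\Delta\varphi\ge-nR^{-2}\mathbf 1_{B_{2R}}$ in the sense of distributions. Using Proposition~\ref{prop:harn}(ii) with $s=1$, then \eqref{lower} and volume doubling, we get
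\begin{equation}\label{mass1}
\int_{B_R}(-\Delta f)\le\frac C{R^2}\int_{B_{2R}}f\le\frac C{R^2}\,|B_{2R}|\inf_{B_{2R}}f\le CR^{-n}|B_R| .
\end{equation}

\noindent\emph{Lower bound for the local mass.}
Let $x\in\cR$ with $V(x)\le t$. Since $Z$ is $1$-Lipschitz, in $B(x,1)$ we have $1\le V\le C$, $\tau\le C$ and $P\ge1/C$. By Lemma~\ref{lem:growth}, the oscillation of $V$ in $\overline B(x,\frac12)$ is at least $c>0$.

Consequently $V$ differs from its mean over $B(x,1)$ by at least $c/4$ on some ball of fixed radius contained in $B(x,1)$. Propositions~\ref{prop:comp}(ii) and \ref{prop:harn}(i) give $\int_{B(x,1)}\tau\ge c'|B(x,1)|$. As $\tau^q\ge\tau/C$ in this ball,
\begin{equation}\label{mass2}
\int_{B(x,1)}(-\Delta f)\ge c''|B(x,1)| .
\end{equation}

\noindent\emph{Conclusion.}
Take $J$ points $x_j\in\cR\cap\{V\le t\}$ whose unit balls are disjoint. Choose $R\ge1$ so that $B_R$ contains these balls. Then
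\[
|B(x_j,1)|\ge(2R)^{-n}|B(x_j,2R)|\ge(2R)^{-n}|B_R| .
\]
By \eqref{mass1} and \eqref{mass2}, $J$ is at most a constant independent of $R$. So the set is bounded.
\end{proof}

\begin{lemma}\label{lem:attain}
There is a point at which $P=1$ and $Z>0$.
\end{lemma}

\begin{proof}
Let $\eps>0$. By Lemma~\ref{lem:proper}, the function $F_\eps:=P-\eps\log V$ attains its maximum over $\overline\cR$ at some point $x_\eps$. Since $V\ge1$ and $\sup_\cR P=1$, we have $P(x_\eps)\to1$ as $\eps\to0$.

If $k\tau^\gamma(x_\eps)>a\sigma$, then $x_\eps$ lies in the open set $\cR$, and $\cL F_\eps(x_\eps)>0$ by \eqref{LP}. This is impossible. Hence $V(x_\eps)=(\tau^\gamma(x_\eps)+1)/P(x_\eps)$ stays bounded as $\eps\to0$. By Lemma~\ref{lem:proper} again, a subsequence of $x_\eps$ converges to a point $\bar x$ with $P(\bar x)=1$.

If $Z(\bar x)>0$, we are done. Suppose that $Z(\bar x)=0$. By \eqref{lower}, there is $\eta\in(0,1)$ such that $\max_{\overline B(\bar x,r)}Z\ge\eta r$ for all large $r$. Apply Lemma~\ref{lem:conf} with $r$ so large that $\delta r>1$. It shows that the component $D$ of $\{Z<1\}$ containing $\bar x$ is bounded. By Lemma~\ref{lem:MP}, $P=1$ at some point of $\partial D$, and $Z=1$ there.
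\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:class}}

Let $x_1$ be the point given by Lemma~\ref{lem:attain}, and let $\Omega$ be the component of $\{Z>0\}$ containing it. At every point of $\Omega$ where $P=1$ we have $\tau^\gamma=V-1>0$, so the coefficients of $\cL$ are bounded nearby. By \eqref{LP} and the strong maximum principle, $\{P=1\}\cap\Omega$ is open. It is also closed in $\Omega$. Hence $P\equiv1$ in $\Omega$, and Lemma~\ref{lem:Z} gives
\[
|\nabla Z|=1,\qquad \Delta(Z^{2-n})=0\qquad\text{in }\Omega .
\]

Follow the integral curve of $-\nabla Z$ from $x_1$. It has unit speed, and $Z$ decreases along it at unit rate. By completeness, it stays in $\Omega$ for times less than $Z(x_1)$ and converges to a point $x_*$ with $Z(x_*)=0$. Put $d=d(x_*,\cdot)$. Then $d(x_1)\le Z(x_1)$, while $Z\le d$ on $M$ because $Z$ is $1$-Lipschitz.

Thus $Z^{2-n}-d^{2-n}$ is nonnegative in $\Omega$ and vanishes at $x_1$. By Proposition~\ref{prop:comp}(i) it is superharmonic, and therefore $Z\equiv d$ in $\Omega$. Since $Z=0$ on $\partial\Omega$, it follows that $\partial\Omega=\{x_*\}$. As $M\setminus\{x_*\}$ is connected, $\Omega=M\setminus\{x_*\}$.

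So $d$ is smooth away from $x_*$ and $d^{2-n}$ is harmonic there, which means that $\Delta d^2=2n$. Integrating over $B(x_*,r)$ gives
\[
n|B(x_*,r)|=r\,\frac{d}{dr}|B(x_*,r)| .
\]
Hence all balls centered at $x_*$ have Euclidean volume. By Proposition~\ref{prop:comp}(ii), $M$ is isometric to $\R^n$.

Finally, \eqref{Z} gives $V=1+(|x-x_*|/\theta)^\theta$. Undoing \eqref{scaling}, we find
\[
V=\frac{\mu^\theta+|x-x_*|^\theta}{\theta\mu^{\theta-1}}\quad\text{for some }\mu>0 .
\]
Since $k=(n-2)/\theta$ and $\theta(ak^{1-q})^{1/\gamma}=K$, this is \eqref{bubble}. \qed

\section{The range $1\le q<2$}\label{sec:large}

Now $0<\gamma\le1$, and \eqref{V} and \eqref{Bochner} remain valid. In $\cR$ we set
\[
Y:=\frac\tau V,\qquad t:=\log\tau,\qquad z:=a\tau^{-\gamma}=ae^{-\gamma t},
\]
so that $\Delta V=(a+z)\tau Y$. We use a Bernstein function that is comparable to $Y$ but is modified for intermediate values of $z$.

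\subsection{Choice of the weight}

\begin{lemma}\label{lem:weight}
There is a smooth bounded function $\chi\ge1$ on $[0,\infty)$, with $\chi(z)\le1+z$ and $\chi(z)=1$ for large $z$, such that $H:=a+z-\chi$ satisfies
\begin{equation}\label{G}
G:=\frac{H^2}{n-1}+(\chi-1)H-\gamma\chi zH'\ge c\,(1+z)^2,\qquad z\ge0,
\end{equation}
for some $c>0$.
\end{lemma}

\begin{proof}
Let $\omega_0:=k/a\in(0,1)$ and $z_0:=4(n-1)/\omega_0^2>1$. Choose a smooth function $\omega$ with $\omega=\omega_0$ on $[0,z_0]$, $\omega=1$ for large $z$, and
\[
0\le z\omega'\le\frac{\omega_0^2}{8(n-1)} .
\]
This is possible because $\int^\infty dz/z=\infty$. Put $\chi:=1+(1-\omega)z$, so that $H=k+\omega z$. Since $\gamma\le1$ and $H'\ge0$,
\[
G-\frac{H^2}{n-1}\ge(\chi-1)H-\chi zH'=\bigl((1-\omega)k-\omega\bigr)z-\chi z^2\omega' .
\]
For $z\le z_0$ the right-hand side vanishes. For $z\ge z_0$ it is at least
\[
-z-\frac{\omega_0^2z^2}{4(n-1)}\ge-\frac{\omega_0^2z^2}{2(n-1)}\ge-\frac{H^2}{2(n-1)} .
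\]
Hence $G\ge(k+\omega_0z)^2/(2(n-1))$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:large}}

Define $\Psi$ by $\Psi(0)=0$ and $\Psi'(t)=1/\chi(ae^{-\gamma t})$. The function $\Psi'-1$ vanishes for very negative $t$ and is $O(e^{-\gamma t})$ as $t\to\infty$. So $\Psi(t)-t$ is bounded, and $Q:=\Psi(t)-\log V$ satisfies
\begin{equation}\label{QY}
C^{-1}Y\le e^Q\le CY\quad\text{in }\cR .
\end{equation}

\noindent\emph{Step 1: a coercive inequality.}
Let $E:=|\nabla Q|/Y$. We have $\nabla t=\chi Ye_1+\chi\nabla Q$ and $z_1=-\gamma zt_1$. Since $\chi$ is bounded, it follows that
\begin{align*}
|\nabla t|^2&=Y^2\bigl[\chi^2+O(E+E^2)\bigr],\\
\tau^{-1}(\Delta V-\tau_1)&=(a+z)Y-t_1=Y\bigl[H+O(E)\bigr],\\
\tau^{-1}(\Delta V)_1&=Y^2\bigl[(2(a+z)-\gamma z)\chi-(a+z)+O((1+z)E)\bigr].
\end{align*}
Moreover $\Delta\log V=(a+z-1)Y^2$ and $\Psi''=\gamma z\chi'/\chi^2$, and $z\chi'$ is bounded. We insert these formulas and \eqref{Bochner} into
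\[
\chi\Delta Q=\frac{\Delta\tau}\tau-|\nabla t|^2+\chi\Psi''|\nabla t|^2-\chi\Delta\log V .
\]
After division by $Y^2$, the terms that do not involve $E$ add up to
\[
\frac{H^2}{n-1}+(2(a+z)-\gamma z)\chi-(a+z)-\chi^2+\gamma z\chi\chi'-\chi(a+z-1).
\]
This equals $G$, because $a+z=H+\chi$ and $H'=1-\chi'$. Thus
\[
\chi\Delta Q\ge Y^2\bigl[G-C(1+z)E-CE^2\bigr].
\]
By \eqref{G} and Young's inequality,
\begin{equation}\label{Qineq}
\Delta Q\ge cY^2-C|\nabla Q|^2\quad\text{in }\cR .
\end{equation}

\noindent\emph{Step 2: localization.}
We may assume that $x\in\cR$ and that $u$ is a positive solution near $\overline B(x,R)$. Let $\psi:=R^2-d(x,\cdot)^2$. By \eqref{QY}, $\psi e^Q$ tends to $0$ at critical points of $V$ and on $\partial B(x,R)$. It therefore attains its maximum at some $y\in\cR\cap B(x,R)$. By Proposition~\ref{prop:comp}(i), at $y$ we have
\[
|\nabla Q|\le\frac{2R}\psi,\qquad \Delta Q\le\frac{2n}\psi+\frac{4R^2}{\psi^2}\le\frac{CR^2}{\psi^2}.
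\]
Then \eqref{Qineq} gives $\psi(y)Y(y)\le CR$, and \eqref{QY} gives $R^2Y(x)\le CR$. Since $Y=|\nabla u|/(ku)$, this is the stated estimate. For a solution on $M$, let $R\to\infty$. \qed

\appendix

\section{Auxiliary results: comparison geometry and Harnack inequality}\label{sec:app}

We assume \eqref{M}. The first proposition collects the Laplacian comparison theorem, in Calabi's form \cite{Cal}, and the Bishop--Gromov theorem; see also \cite{Li}.

\begin{proposition}\label{prop:comp}
Let $x\in M$ and $d=d(x,\cdot)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For $y\ne x$ and $\eps>0$, there is a smooth function $\bar d\ge d$ near $y$ such that
\[
\bar d(y)=d(y),\qquad |\nabla\bar d|=1,\qquad \Delta\bar d(y)\le\frac{n-1}{d(y)}+\eps .
\]
Also $\Delta d^2\le2n$ in the sense of distributions, and $d^{2-n}$ is subharmonic in $M\setminus\{x\}$. The weak and strong maximum principles hold for such continuous subharmonic functions.
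\item The ratio $|B(x,r)|/r^n$ is nonincreasing in $r$. If it equals the volume of the Euclidean unit ball for all $r$, then $M$ is isometric to $\R^n$.
\end{enumerate}
\end{proposition}

We use (i) at maximum points of expressions that are nonincreasing in $d$. There one replaces $d$ by $\bar d$ and lets $\eps\to0$. The effect is that one may compute as if $d$ were smooth, with $|\nabla d|=1$ and $\Delta d\le(n-1)/d$. At the point $x$ itself, $d^2$ is smooth.

\begin{proposition}\label{prop:harn}
Let $B=B(x,r)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $f\in C^1(\overline B)$ has mean $f_B$ over $B$, then $\int_B|f-f_B|\le C(n)\,r\int_B|\nabla f|$.
\item Let $0<s<\frac n{n-2}$. If $f\in C^2(B(x,2r))$ is positive and superharmonic, then
\[
\Bigl(\frac1{|B|}\int_Bf^s\Bigr)^{1/s}\le C(n,s)\inf_Bf .
\]
\end{enumerate}
\end{proposition}

Part (i) is Buser's inequality \cite{Bus}. Part (ii) is the weak Harnack inequality of Moser and Trudinger \cite[Theorem~8.18]{GT}. Its proof needs only volume doubling, the Poincar\'e inequality, and the local Sobolev inequality with exponent $2n/(n-2)$ for normalized volume. Under \eqref{M} these hold with constants depending only on $n$; see \cite{SC1,SC2}.

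{\small
\begin{thebibliography}{99}

\bibitem{BV} M.-F. Bidaut-V\'eron, Liouville results and asymptotics of solutions of a quasilinear elliptic equation with supercritical source gradient term, Adv. Nonlinear Stud. 21 (2021).

\bibitem{BGV} M.-F. Bidaut-V\'eron, M. Garc\'{\i}a-Huidobro, L. V\'eron, Estimates of solutions of elliptic equations with a source reaction term involving the product of the function and its gradient, Duke Math. J. 168 (2019), 1487--1537.

\bibitem{Bus} P. Buser, A note on the isoperimetric constant, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 213--230.

\bibitem{Caf} L. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{Cal} E. Calabi, An extension of E. Hopf's maximum principle with an application to Riemannian geometry, Duke Math. J. 25 (1958), 45--56.

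\bibitem{CM} G. Catino, D. D. Monticelli, Semilinear elliptic equations on manifolds with nonnegative Ricci curvature, J. Eur. Math. Soc.

\bibitem{CFP} G. Ciraolo, A. Farina, C. C. Polvara, Classification results, rigidity theorems and semilinear PDEs on Riemannian manifolds: a $P$-function approach, J. Eur. Math. Soc.

\bibitem{Col} T. H. Colding, New monotonicity formulas for Ricci curvature and applications. I, Acta Math. 209 (2012), 229--263.

\bibitem{DSWZ} J. Dou, B. Shi, T. Wu, H. Zhu, Classification of positive solutions to a class of Laplace equations with a gradient term, preprint (2025).

\bibitem{FPS} R. Filippucci, P. Pucci, Ph. Souplet, A Liouville-type theorem for an elliptic equation with superquadratic growth in the gradient, Adv. Nonlinear Stud. 20 (2020).

\bibitem{FMM} M. Fogagnolo, A. Malchiodi, L. Mazzieri, A note on the critical Laplace equation and Ricci curvature, J. Geom. Anal. 33 (2023).

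\bibitem{GS} B. Gidas, J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, Comm. Pure Appl. Math. 34 (1981), 525--598.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.

\bibitem{HHW} J. He, J. Hu, Y. Wang, Nash--Moser iteration approach to the logarithmic gradient estimates and Liouville properties of quasilinear elliptic equations on manifolds, Math. Z. 313 (2026), No. 6.

\bibitem{Kro} P. Kr\"oger, On the spectral gap for compact manifolds, J. Differential Geom. 36 (1992), 315--330.

\bibitem{Li} P. Li, Geometric Analysis, Cambridge University Press, 2012.

\bibitem{LZ} Y. Y. Li, L. Zhang, Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations, J. Anal. Math. 90 (2003), 27--87.

\bibitem{LZh} W. Liang, Z. Zhang, Liouville-type theorems and universal estimates for semilinear elliptic equations involving the product of the function and its gradient, arXiv:2609.17149.

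\bibitem{Lu} Z. Lu, Global and local properties of solutions of elliptic equations with a nonlinear term involving the product of the function and its gradient, arXiv:2602.19999.

\bibitem{MW} X.-N. Ma, W. Wu, Liouville theorem for elliptic equations with a source reaction term involving the product of the function and its gradient in $\R^n$, Bull. Sci. Math. (2026).

\bibitem{Mod} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, Comm. Pure Appl. Math. 38 (1985), 679--684.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. I, Duke Math. J. 139 (2007), 555--579.

\bibitem{SC1} L. Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, J. Differential Geom. 36 (1992), 417--450.

\bibitem{SC2} L. Saloff-Coste, Aspects of Sobolev-Type Inequalities, Cambridge University Press, 2002.

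\bibitem{ST} Ph. Souplet, B. T. Torebek, Strong gradient absorption and initial decay prevent blow-up, arXiv:2610.28913.

\bibitem{WYZ} T. Wu, J. Yan, H. Zhu, The $m$-Laplace equation with a gradient term I: Liouville theorem in the second subcritical case, arXiv:2609.30006.

\bibitem{Zh} Y. R.-Y. Zhang, Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality, arXiv:2608.09113.

\end{thebibliography}
}

\end{document}
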